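\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
 {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bfseries}}
\makeatother

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
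\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Unfolding Wild Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an $\ell$-adic local system on an affine curve in characteristic $p$, we
ask whether it lifts to characteristic zero with no change in cohomology, its
wild ramification being traded for tame ramification at finitely many new
points. For characters, this follows from the Oort conjecture. We prove that
such a lift exists in every rank and for every $p$.
\end{abstract}

\section{Introduction}\label{Sintro}

Is every wild singularity in characteristic $p$ a collision of tame
singularities in characteristic zero? We show that, for local systems on
curves, it is.

Let $X$ be a smooth projective curve over an algebraically closed field of
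characteristic $p$, let $Z\subset X$ be finite and nonempty, and let $\mc V$ be
an $\ell$-adic or mod $\ell$ local system on $U=X\setminus Z$. Fix a smooth lift
$\mc X$ of $X$ to characteristic zero, and sections $\mc Z$ lifting $Z$. If
$\mc V$ is wildly ramified, it does not extend to $\mc X\setminus\mc Z$. We
therefore allow a finite set $B$ of new branch points on the generic fiber, all
specializing into $Z$. A \emph{lift} of $\mc V$ is a local system $\mc L$ on
$\mc X\setminus(\mc Z\cup\overline B)$ whose restriction to $U$ is $\mc V$. Write
$\drop_b(\mc L)$ for the codimension of the invariants of the local monodromy at
$b$, and $\sw_z(\mc V)$ for the Swan conductor at $z$. Every lift satisfies
\begin{equation}\label{Eineq}
 \sum_{b\in B}\drop_b(\mc L)\ \geq\ \sum_{z\in Z}\sw_z(\mc V),
\end{equation}
and the difference of the two sides measures the vanishing cycles. Our main
result (Theorem \ref{Tmain}) is that \emph{every $\mc V$ has a lift for which
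\eqref{Eineq} is an equality}. The lift then has the same cohomology as $\mc V$.
There is no hypothesis on the rank, on $p$, or on the monodromy. Moreover, $B$
can be placed arbitrarily close to $\mc Z$. With mod $\ell$ coefficients one can
pass to the limit, and obtain an analytic local system with no new branch points
at all (Corollary \ref{Canalytic}).

The question is the analog for sheaves of the \emph{local lifting problem} for
Galois covers. Tame local systems lift with $B=\emptyset$ by Grothendieck's
theory \cite{SGA1}. Garuti \cite{Ga} showed that every Galois cover lifts once new
branch points are allowed, but his lifts need not give equality in
\eqref{Eineq}. The Oort conjecture, proved by Obus--Wewers \cite{OW} and Pop
\cite{Po}, gives equality for characters of finite order, with a lift of the same
order. For most non-cyclic groups the lifting problem for covers is obstructed
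(\cite{Ber}, \cite{CGH}), and the positive results, which now include the dihedral
groups of order $2p^n$ for odd $p$ (\cite{SO}), concern special groups. In fact,
equality in \eqref{Eineq} cannot always be reached without enlarging the
monodromy group (Remark \ref{Rquaternion}). If the group may grow, then pushing
forward lifts of rank one handles local monodromy that is induced from
characters, and Brauer's theorem gives a statement about virtual local systems.
But for every $p$ there are irreducible local representations that are not
induced from characters; the first example has $p=2$ and image
$\mathrm{SL}_2(\mathbb F_3)$. To our knowledge, the problem was open in general
for these.

Our approach is to construct the limiting analytic object first. We extend each
irreducible representation of the inertia group from the boundary of a $p$-adic
disk to the whole punctured disk. Near the center, the extension behaves like
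$\exp\varphi(t^{1/n})$, where $\varphi$ has a pole of order equal to the Swan
conductor. Replacing $\exp\varphi$ by $(1+p^N\varphi)^{1/p^N}$ then breaks the
singularity into the right number of tame ones. The extension is built by an
induction borrowed from Henniart's proof of the numerical local Langlands
conjecture \cite{He}: every irreducible representation can be reached from a
character by twists, tame inductions and local Fourier transforms. The main step
is to perform the Fourier transform on the punctured disk while controlling both
of its ends. The exponential sheaf that we use, and the Fourier transform built
from it, are due to Ramero (\cite{Ra98}, \cite{Ra05}). Our stationary phase
computation is modeled on those of Fu \cite{Fu} and Abbes--Saito \cite{AS}. Their
formulas require hypotheses on $p$ or on the ramification, which we avoid because
our phase functions live in characteristic zero.

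In \S\ref{Sdisks}, we study exponential singularities and show how to unfold
them. In \S\ref{Sreps}, we collect the facts about representations that drive the
induction. In \S\ref{Smodels}, we construct the extensions to the punctured disk;
the central result there is Proposition \ref{Pfourier}. The lifting theorem is
deduced in \S\ref{Smain}.

\subsection{Notation/Conventions.}

The field $k$ is algebraically closed of characteristic $p$, and $C$ is the
completed algebraic closure of $W(k)[1/p]$, with ring of integers $\OO_C$. We fix
$\pi\in C$ with $\pi^{p-1}=-p$, a prime $\ell\neq p$, and an embedding of
$\mu_{p^\infty}(C)$ into $\Lambda^\times$, where $\Lambda=\Fl$. Coefficients are in
$\Lambda$ unless we say otherwise. An object with coefficients in $\Zl$ is
understood to be defined and free over the integers $O$ of a finite extension of
$\mathbb Q_\ell$, and is treated as a compatible system modulo the powers of the
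maximal ideal $\lambda\subset O$. Tate twists are suppressed.

We write $I$ for the absolute Galois group of $k((t))$, $P$ for its wild inertia
subgroup, and $I^j$ for its upper ramification groups. For $p\nmid e$, the
subgroup $I_e$ corresponds to $k((t^{1/e}))$. Representations are continuous and of
finite rank.

Analytic spaces and their \'etale cohomology are those of Berkovich \cite{Be93}.
From there we use the following facts: the stalks of $Rf_!$ are the compactly
supported cohomology of the geometric fibers (\S5.3); the comparison theorem for
compact supports (\S7.1); and the trace map and Poincar\'e duality (\S\S7.2--7.3).
A local system is a locally constant sheaf of finite rank. On a compact space it
is defined over a finite field and is trivialized by a finite \'etale cover. We
put $D^*=\{0<|t|<1\}$, and $[n]$ denotes the map $u\mapsto u^n$.

\section{Local systems on punctured disks}\label{Sdisks}

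\subsection{Canonical lifts.}\label{Scanonical}

We recall some standard constructions (see \cite{Ma}, \cite{Cr}). A
\emph{boundary annulus} is a set $\{\rho<|t|<1\}$, and the \emph{boundary germ} of
a local system is its class under restriction to smaller and smaller boundary
annuli. A finite Galois extension $k((u))/k((t))$ lifts uniquely to an unramified
extension of the bounded Robba ring. This gives a finite \'etale cover, with the
same group, of a boundary annulus in the $t$-disk by one in the $u$-disk. Thus a
representation $V$ of $I$ defines a boundary germ $V^\natural$. The functor
$V\mapsto V^\natural$ is exact and fully faithful, preserves irreducibility, and
commutes with tensor products and with induction from $I_e$. If $V$ is tame, the
cover is $[e]$ for some $e$ prime to $p$, so $V^\natural$ extends canonically to
$D^*$. We use the same notation for this extension.

Now let $\mc X$ be a smooth projective curve over $\OO_C$ with special fiber $X$,
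and let $\mc V$ be a local system on an affine open $U\subset X$. It lifts uniquely
to the formal completion of $\mc X$ along $U$, and so gives a local system
$\mc V^\natural$ on the tube $\tube U\subset\mc X_C^\an$. This extends to an open
neighborhood of the tube. Its boundary germ in the residue disk of
$z\in X\setminus U$ is $V_z^\natural$, where $V_z$ is the local monodromy
representation. By \cite[\S\S4--5]{Be94}, there is a functorial isomorphism
\begin{equation}\label{Etube}
 R\Gamma(\tube U,\mc V^\natural)\cong R\Gamma(U,\mc V).
\end{equation}
The same holds over any complete algebraically closed extension of $C$.

A local system is \emph{of Kummer type} at a puncture if, on a small punctured
disk, it is trivialized by a root of a parameter. Suppose that a local system on
the complement of finitely many points in $\mc X_C^\an$ is of Kummer type at all
of them. Then it is trivialized by a finite cover that extends over the
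punctures, so it is algebraic by GAGA.

\subsection{Kummer and exponential sheaves.}

The remainder of \S\ref{Sdisks} is valid over any complete algebraically closed
extension of $C$. A \emph{Kummer sheaf} is a rank one local system $K$ on $\GG_m$
that is trivialized by some $[n]$, where $n$ may be divisible by $p$. Its pullback
by an invertible function $f$ is written $K(f)$. We have
$K(fg)\cong K(f)\otimes K(g)$, and $K(f)$ is trivial if $f$ is uniformly close
enough to $1$. Let $K_N$ be the Kummer sheaf attached to the $\mu_{p^N}$-torsor
$[p^N]$.

The logarithm $\{|w-1|<1\}\to\aff^{1,\an}$ is an \'etale $\mu_{p^\infty}$-torsor.
Following \cite{Ra98}, we let $E$ be the associated rank one local system, and
$E(f)$ its pullback by a function $f$. Write $\xi$ for the coordinate on $\aff^1$.
\begin{enumerate}
\item[(E1)] $E(f+g)\cong E(f)\otimes E(g)$, and $E(f)$ is trivial if $|f|<|\pi|$
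everywhere.
\item[(E2)] On any disk $\{|\xi|\leq r\}$, we have $E\cong K_N(1+p^N\xi)$ for all
large $N$.
\item[(E3)] On $\{|\xi|\leq1\}$, we have $E(\pi\xi)\cong\mc L_\psi^\natural$, where
$\mc L_\psi$ is the Artin--Schreier sheaf of a nontrivial character $\psi$ of
$\mathbb F_p$.
\end{enumerate}
Property (E1) is clear. For (E2), the solutions of $w^{p^N}=\exp(p^N\xi)$ form a
subtorsor of $\log w=\xi$. The quotient $\exp(p^N\xi)/(1+p^N\xi)$ is
$1+O(p^{2N}\xi^2/2)$, so it is a $p^N$th power for large $N$. For (E3), note that
$\pi^{-1}\log(1+\pi v)$ has integral coefficients and reduces to $v-v^p$.

\subsection{Acyclic circles.}\label{Sacyclic}

Call a sheaf $F$ on an annulus \emph{acyclic at radius $r$} if
$R\Gamma(\{|t|=r\},F)=0$. The function $|t|$ is a proper map to an interval, and
the stalks of the derived direct image of $F$ are the cohomology groups of the
circles. So if $F$ is acyclic at all radii in an interval $J$, then both
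$R\Gamma_c$ and $R\Gamma$ vanish on $\{|t|\in J\}$. For the same reason, cutting
off such an annulus at an end of a curve changes neither $R\Gamma_c$ nor
$R\Gamma$, and the two agree if all the ends are of this kind.

For example, if $V$ is tame and $V^I=0$, then $V^\natural$ is acyclic at all radii.
Indeed, it is a successive extension of nontrivial Kummer sheaves of order prime
to $p\ell$, and the deck group of $[e]$ acts trivially on the cohomology of a
circle.

\begin{lem}\label{Lacyclic}
Let $\varphi\in u^{-1}C[u^{-1}]$ have degree $d>0$, and let $K$ be a Kummer sheaf.
There exist $r_0>0$ and $N_0$ such that, for all $r\leq r_0$ and $N\geq N_0$, the
sheaves
\[
 E(\varphi)\otimes K\qquad\text{and}\qquad K_N(1+p^N\varphi)\otimes K
\]
are acyclic at radius $r$. Here the second sheaf is extended by zero across the
zeroes of $1+p^N\varphi$.
\end{lem}

\begin{proof}
By (E2), it suffices to treat the second sheaf. Near $u=0$ we have
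$\varphi=v^{-d}$ for a parameter $v$, and $K(u)\cong K(v)$. The direct image of
$K(v)$ under $\xi=v^{-d}$ is a successive extension of Kummer sheaves. So it is
enough to show that $F=K_N(1+p^N\xi)\otimes K(\xi)$ has no cohomology on
$S_r=\{|\xi|=r\}$ for $r$ and $N$ large, independently of each other.

Choose $\epsilon<1$ such that $K(f)$ is trivial whenever $|f-1|\leq\epsilon$. Assume
that $r\geq|\pi|/\epsilon$, $N\geq1$ and $|p^N\pi|\leq\epsilon$. Put $w=1+p^N\xi$, so
that $F\cong K_N(w)\otimes K(w-1)$. Consider the group
$\Gamma=\{|\zeta-1|\leq|p^N\pi|\}$. The map $[p^N]$ makes the disk
$\{|\zeta-1|\leq|\pi|\}$ a $\mu_p$-torsor over $\Gamma$. Since closed disks have the
cohomology of a point, we get $R\Gamma(\Gamma,K_N)=0$. For $\zeta\in\Gamma$ and
$w\in S_r$,
\[
 \left|\frac{\zeta w-1}{w-1}-1\right|
 =|\zeta-1|\left|\frac{w}{w-1}\right|
 \leq\max\left(|p^N\pi|,\frac{|\pi|}{r}\right)\leq\epsilon .
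\]
Hence multiplication defines a map $\alpha\colon\Gamma\times S_r\to S_r$, and
$\alpha^*F\cong K_N\boxtimes F$. Projecting to $S_r$ shows that $\alpha^*F$ has no
cohomology. As $\alpha$ has the section $\zeta=1$, neither does $F$.
\end{proof}

\subsection{Unfolding.}

\begin{defn}
A local system on a punctured disk is \emph{elementary of type $(n,d)$} if, near
the puncture, it is isomorphic to $[n]_*(E(\varphi)\otimes K)$. Here $K$ is a Kummer
sheaf and $\varphi\in u^{-1}C[u^{-1}]$ has degree $d$, with $\varphi=0$ if $d=0$.
\end{defn}

\begin{lem}\label{Lunfold}
Let $L$ be a local system on a punctured disk $\Delta$ that is elementary of type
$(n,d)$. For every sufficiently small $\rho$, there are a finite set
$B\subset\{0<|t|<\rho\}$ and a local system $L^B$ on $\Delta\setminus B$, equal to $L$
on $\{|t|\geq\rho\}$, with the following properties.
\begin{enumerate}
\item $L^B$ is of Kummer type at $0$ and at the points of $B$.
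\item Its monodromy at each $b\in B$ has $p$-power order, and
$\sum_{b\in B}\drop_b(L^B)=d$.
\item If $d>0$, then $L$ and the direct image of $L^B$ across $B$ are both acyclic
at all radii less than $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
If $d=0$, take $B=\emptyset$. Otherwise, let $N$ be large. Then $1+p^N\varphi$ has $d$
simple zeroes, all with $0<|u|^n<\rho/2$, and $E(\varphi)\cong K_N(1+p^N\varphi)$ on
$\{\rho/2<|u|^n<\rho\}$ by (E2). Let $B$ be the image of the zeroes under $[n]$. Glue
$L$ on $\{|t|>\rho/2\}$ to $[n]_*(K_N(1+p^N\varphi)\otimes K)$ on $\{|t|<\rho\}$. The
latter is algebraic, which gives (i). Since $[n]$ is \'etale over $B$, the
monodromy at $b$ is diagonal, with one eigenvalue of order $p^N$ for each zero
above $b$ and all other eigenvalues equal to $1$. This gives (ii). Part (iii) is
Lemma \ref{Lacyclic}.
\end{proof}

\subsection{An index formula.}

\begin{lem}\label{Lindex}
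Let $\Sigma\subset C$ be finite, and let $F$ be a local system on
$S=\aff^{1,\an}\setminus\Sigma$. Assume that $F$ is tame without invariants near each
point of $\Sigma$, and is elementary of type $(m,d)$ at $\infty$, with $d>0$. Then
$R\Gamma_c(S,F)=R\Gamma(S,F)$ is concentrated in degree $1$, where it has dimension
$d+m(|\Sigma|-1)$. The cup product $H^1_c(S,F)\times H^1_c(S,F^\vee)\to\Lambda$ is a
perfect pairing.
\end{lem}

\begin{proof}
Both $F$ and $F^\vee$ are acyclic at all radii near each end of $S$. So for both
sheaves $R\Gamma_c=R\Gamma$, and we may compute these on a relatively compact open
subset, where $F$ is defined over a finite field. As $H^0_c=0$, Poincar\'e duality
gives the vanishing of $H^2_c$ and the perfectness of the pairing. By Lemma
\ref{Lunfold}(iii), unfolding $F$ at $\infty$ does not change $R\Gamma_c$. The
unfolded sheaf is algebraic. We are in characteristic zero, so by Lemma
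\ref{Lunfold}(ii) its Euler characteristic is $m(1-|\Sigma|)-d$.
\end{proof}

\section{Representations of the inertia group}\label{Sreps}

The results of this section are known. We put them in the form that we need.

\subsection{Clifford theory.}

A representation of $I$ or $I_e$ is \emph{$P$-irreducible} if its restriction to
$P$ is irreducible (over $\Ql$, in the case of $\Zl$-coefficients). The group $P$
acts on any representation through a finite $p$-group. So a $P$-irreducible
representation has $p$-power dimension, and its reduction modulo $\ell$ is again
$P$-irreducible.

\begin{lem}\label{Lclifford}
\begin{enumerate}
\item Every representation of $I$ over $\Lambda$ or $\Zl$ is a direct sum of
representations $\Ind_{I_e}^I(M\otimes T)$, with $M$ a $P$-irreducible
representation of finite image and $T$ tame.
\item An irreducible representation over $\Lambda$ or $\Ql$ is induced from a
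$P$-irreducible representation of some $I_e$. In the second case, its reduction is
irreducible.
\item A $P$-irreducible representation over $\Lambda$ lifts to $\Zl$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $I$ permutes the $P$-isotypic components, and the stabilizer of a
component $V'$ is some $I_e$. Now $I_e$ is the semidirect product of $P$ with a
procyclic group. A generator of the latter acts on the irreducible constituent of
$V'|_P$ by an intertwining operator, which we can scale to have finite order prime
to $p$. This extends the constituent to a representation $M$ of $I_e$. Then
$V'=M\otimes\Hom_P(M,V')$, which proves (i).

If the representation is irreducible, there is one summand and $T$ has rank one.
The restriction to $P$ is then a sum of distinct irreducibles, permuted
transitively by $I$, and this property survives reduction. This proves (ii). For
(iii), lift the restriction to $P$, extend it as above, and correct by a tame
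character.
\end{proof}

\subsection{Twisting.}

\begin{lem}\label{Ltwist}
Let $V$ be $P$-irreducible of dimension $n$, and suppose that $\sw(V)=nj$ for an
integer $j\geq1$. Then there is a character $\chi$ of $I$ with $\sw(\chi)=j$ and
$\sw(V\otimes\chi^{-1})<nj$.
\end{lem}

\begin{proof}
The only break of $V$ is $j$. The image of $I^j$ is central in the image of $P$
(\cite[IV, \S2]{Se79}), so $I^j$ acts by scalars. Let $k((u))/k((t))$ be the
extension cut out by the projective representation, let $I'\subset I$ be the
corresponding subgroup, and let $h$ be the Herbrand function from the upper to the
lower numbering. All breaks of this extension are less than $j$. So
$I^j=(I')^{h(j)}$, and $I'$ acts on $V$ through a character $\theta$ of Swan
conductor $h(j)$.

Write $\mc U_t^\bullet$ and $\mc U_u^\bullet$ for the unit filtrations. By Serre's
class field theory \cite{Se61}, the characters of $I$ of Swan conductor at most
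$j$, modulo those of smaller conductor, are the characters of the fundamental
group of $\mc U_t^j/\mc U_t^{j+1}$. The same holds for $I'$, and restriction of
characters is dual to the norm. Since $j$ is not a break, the norm
\[
 \mc U_u^{h(j)}/\mc U_u^{h(j)+1}\longrightarrow\mc U_t^j/\mc U_t^{j+1}
\]
is bijective (\cite[V, \S6]{Se79}), so it induces an isomorphism of fundamental
groups. Hence $\theta$ agrees on $I^j$ with a character $\chi$ of $I$ of Swan
conductor $j$. Then $I^j$ acts trivially on $V\otimes\chi^{-1}$.
\end{proof}

\subsection{Laumon's local Fourier transform.}

Put $U_0=\aff^1_k\setminus\{0,1\}$, with coordinate $x$. For a local system $\mc W$
on $U_0$, consider the $\Gal(k(y))$-module
\[
 H(\mc W)=H^1_c\bigl(U_0\otimes_k\overline{k(y)},\ \mc W\otimes\mc L_\psi(xy)\bigr).
\]
We identify $I$ with the inertia group at $x=\infty$ or at $y=0$, using $t=1/x$ or
$t=y$.

We use two results of Laumon with $\Ql$-coefficients (\cite[\S2.3.2 and
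Th\'eor\`eme 2.4.3]{La87}). First, the local Fourier transform
$\mc F^{(\infty,0')}$ is an equivalence from the representations of $I$ with all
breaks less than $1$ to all representations of $I$. It sends dimension $m$ and Swan
conductor $s$ to dimension $m-s$ and Swan conductor $s$. Second, if
$H^2_c(U_0,\mc W)=0$, then $H(\mc W)|_I$ is an extension of
$\mc F^{(\infty,0')}(W_\infty)$ by a trivial representation.

We also use the Katz--Gabber theorem (\cite[Theorem 1.5.6]{Kz}): every
representation of the inertia group at one end of $\GG_{m,k}$ comes from a local
system on $\GG_{m,k}$ that is tame at the other end.

\begin{prop}\label{Plaumon}
Let $V$ be $P$-irreducible over $\Lambda$, of dimension $n$ and Swan conductor
$s>0$. There is a $\Lambda$-local system $\mc W$ on $U_0$ such that:
\begin{enumerate}
\item its local monodromy $W$ at $\infty$ is irreducible, of dimension $n+s$ and
Swan conductor $s$;
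\item it is tame without invariants at $0$ and at $1$;
\item $V$ is a direct summand of $H(\mc W)|_I$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift $V$ to a $\Ql$-representation $\tilde V$, and write
$\tilde V=\mc F^{(\infty,0')}(\tilde W)$. Then $\tilde W$ is irreducible, of dimension
$n+s$ and Swan conductor $s$. Extend it to $\GG_{m,k}$ by the Katz--Gabber theorem.
Twist the extension by a Kummer sheaf in $(x-1)/x$ of large prime order; this does
not affect $\tilde W$. Let $\tilde{\mc W}$ be a lattice in the result and $\mc W$ its
reduction. Then (ii) holds, and (i) holds by Lemma \ref{Lclifford}(ii).

After twisting by $\mc L_\psi(xy)$, the compactly supported cohomology of $\mc W$ is
concentrated in degree $1$. So $H(\tilde{\mc W})$ is free, with reduction
$H(\mc W)$. By Laumon's second result, the canonical complement to the
$P$-invariants in $H(\tilde{\mc W})$ is a lattice in $\tilde V$. Its reduction is
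$V$.
\end{proof}

\section{Models on the punctured disk}\label{Smodels}

\subsection{Characters, induction and twists.}

\begin{defn}
Let $V$ be a representation of $I$ over $\Lambda$, of dimension $n$ and Swan
conductor $s$. A \emph{model} of $V$ is a local system on $D^*$ that has boundary
germ $V^\natural$ and is elementary of type $(n,s)$.
\end{defn}

\begin{lem}\label{Leasy}
\begin{enumerate}
\item Every character has a model.
\item If a representation $V$ of $I_e$ has a model, then so does $\Ind_{I_e}^IV$.
\item If $V$ is irreducible and has a model, and $\chi$ is a character with
$\sw(\chi)>\sw(V)/\dim V$, then $V\otimes\chi$ has a model.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) restates a theorem of Pulita \cite{Pu}, which goes back to Matsuda
\cite{Ma} for odd $p$. Tame characters give Kummer sheaves, so let $\chi$ have order
$p^{a+1}$. It corresponds to a Witt vector $(f_0,\ldots,f_a)$, where each
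$f_i\in t^{-1}k[t^{-1}]$ is zero or has degree $d_i$ prime to $p$, and
$\sw(\chi)=\max_i p^{a-i}d_i$. Lift the $f_i$ to $t^{-1}W(k)[t^{-1}]$ without changing
their degrees, and let $w_0,\ldots,w_a$ be the ghost components. For a primitive
$p^{a+1}$th root of unity $\zeta$, put
\[
 \varphi=\sum_{i=0}^a(\zeta^{p^i}-1)\,\frac{w_i}{p^i}.
\]
The numbers $p^{a-i}d_i$ are distinct, so $\deg\varphi=\deg w_a=\sw(\chi)$. The cited
theorem says that the series $\exp(p^{a+1}\varphi)$ converges on $\{|t|>\rho\}$ for
some $\rho<1$, and that its $p^{a+1}$th root generates the canonical lift of the
extension cut out by $\chi$. These roots form a subtorsor of $\log w=\varphi$. So
$E(c\varphi)$ has boundary germ $\chi^\natural$ for a suitable integer $c$ prime to
$p$.

For (ii), take the direct image under $[e]$; tame induction preserves the Swan
conductor. For (iii), put $n=\dim V$ and take the tensor product of the two models.
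Its phase near $0$ is $\varphi_V(u)+\varphi_\chi(u^n)$, which has degree
$n\sw(\chi)=\sw(V\otimes\chi)$.
\end{proof}

\subsection{The Fourier transform of a model.}

\begin{prop}\label{Pfourier}
Let $V$ and $W$ be as in Proposition \ref{Plaumon}. If $W$ has a model, then so does
$V$.
\end{prop}

\begin{proof}
Put $m=n+s$. The curve $S=\aff^{1,\an}\setminus\{0,1\}$ is the disjoint union of the
tube $\tube{U_0}$, the punctured residue disks of $0$ and $1$, and the punctured
disk $A=\{|x|>1\}$. Glue $\mc W^\natural$ to the canonical extensions of its tame
germs at $0$ and $1$, and to a model of $W$ on $A$. This gives a local system $L$ on
$S$. Put $Y=\{0<|y|\leq1\}$, with $D^*\subset Y$, and define
\[
 F=L\otimes E(\pi xy)\ \text{ on }S\times Y,\qquad
 G=R^1\pr_!F,\qquad G'=R^1\pr_!(F|_{A\times D^*}),
\]
where $\pr$ is the projection to the $y$-line. We show that $G'$ is a model of $V$.

\medskip\noindent\emph{Step 1: $G$ is a local system of rank $2m$.}
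Near $x=\infty$, write $L=[m]_*(E(\varphi)\otimes K)$, where $x=u^m$ and
$\varphi\in uC[u]$ has degree $s$. There $F$ is the direct image of
$E(\Phi)\otimes K$, with
\[
 \Phi(u,y)=\varphi(u)+\pi yu^m .
\]
Let $y$ be a geometric point of $Y$. Since $y\neq0$ and $m>s$, the fiber $F_y$ is
elementary of type $(m,m)$ at $\infty$. By (E1), $E(\pi xy)$ is trivial on the
residue disks of $0$ and $1$, so $F_y$ is tame without invariants on them. By Lemma
\ref{Lindex}, the stalk $G_y$ has dimension $2m$, and the pairing
$G\times R^1\pr_!F^\vee\to\Lambda$ given by cup product and trace is perfect on every
stalk.

Choose dual bases of the two stalks at $y$, and extend them to sections over an
\'etale neighborhood. The values of the pairing are locally constant, so after
shrinking the neighborhood they form the identity matrix everywhere. The $2m$
sections of $G$ are then independent in every stalk, and so they trivialize $G$.

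\medskip\noindent\emph{Step 2: $G'$ is a local system of rank $n$.}
Let $\bar y$ be the reduction of the geometric point $y$, which lies in an
algebraically closed extension $k'$ of $k$. By (E3) and \eqref{Etube},
\begin{equation}\label{Efiber}
 R\Gamma(\tube{U_0},F_y)\cong
 R\Gamma\bigl(U_0\otimes k',\ \mc W\otimes\mc L_\psi(\bar yx)\bigr).
\end{equation}
The only break of $W$ is $s/m$, which lies strictly between $0$ and $1$. So the sheaf
on the right is totally wild at $\infty$, with Swan conductor $s$ if $\bar y=0$, and
$m$ otherwise. By the Grothendieck--Ogg--Shafarevich formula, \eqref{Efiber} is
concentrated in degree $1$, of dimension $m+s$ if $|y|<1$ and $2m$ if $|y|=1$.

The punctured residue disks of $0$ and $1$ have no cohomology. Also
$H^2_c(A,F_y)=0$ by duality, as $F_y^\vee$ has no nonzero sections near $\infty$. We
obtain an exact sequence
\begin{equation}\label{Eexact}
 0\to H^1_c(A,F_y)\to G_y\to H^1(\tube{U_0},F_y)\to0 .
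\end{equation}
On $\tube{U_0}\times D^*$ the sheaf $E(\pi xy)$ is trivial. Hence, over $D^*$, the
sequence \eqref{Eexact} exhibits $G'$ as the kernel of a surjection from $G$ to a
constant sheaf of rank $m+s$. So $G'$ is a local system of rank $m-s=n$.

\medskip\noindent\emph{Step 3: the boundary germ of $G'$ is $V^\natural$.}
Let $\eta\in Y$ be the Gauss point. At $\eta$, the second map in \eqref{Eexact} is an
isomorphism, by dimension. So the stalk of $G$ at $\eta$ is given by
\eqref{Efiber}, with $k'=\overline{k(y)}$. On the right of \eqref{Efiber}, ordinary
and compactly supported cohomology agree, since the sheaf has no invariants at $0$,
$1$ or $\infty$. By functoriality, the Galois representation of $G$ at $\eta$ is
therefore the inflation of $H(\mc W)$.

A local system is determined near a point by its Galois representation at that
point (\cite[Theorem 3.4.1]{Be93}). Thus, near $\eta$, the sheaf $G$ is the canonical
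lift of a local system on an open subset of $\aff^1_k$ with generic fiber
$H(\mc W)$. Every neighborhood of $\eta$ contains a boundary annulus of $D^*$, so the
boundary germ of $G|_{D^*}$ is $(H(\mc W)|_I)^\natural$. This contains $V^\natural$ by
Proposition \ref{Plaumon}(iii). Being irreducible and nonconstant, $V^\natural$ maps
to zero in the constant sheaf $G/G'$. So it lies in $G'$, and both have rank $n$.

\medskip\noindent\emph{Step 4: $G'$ is elementary of type $(n,s)$.}
Let $au^s$ be the leading term of $\varphi$. The equation $\partial\Phi/\partial u=0$
reads
\[
 y=-\frac{\varphi'(u)}{\pi mu^{m-1}}
  =-\frac{sa}{\pi m}\,u^{-n}\bigl(1+O(u^{-1})\bigr).
\]
Its solutions with $u$ large are parameterized by $y=v^n$ and $u=\gamma(v)$, where
$\gamma(v)=cv^{-1}(1+O(v))$ is analytic on a punctured disk
$\Delta=\{0<|v|<\epsilon\}$ and $c\neq0$. At these points,
\[
 \Phi=\frac nm\,au^s(1+O(v)),\qquad
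 u^2\frac{\partial^2\Phi}{\partial u^2}=-sn\,au^s(1+O(v)).
\]
Both leading coefficients are nonzero, because $C$ has characteristic zero. The
function $v^s\Phi(\gamma(v)(1+w),v^n)$ is analytic near $(v,w)=(0,0)$. So we can write
\[
 \Phi\bigl(\gamma(v)(1+w),v^n\bigr)=\Phi_0(v)+v^{-s}w^2\,b(v,w),
\]
where $\Phi_0$ has a pole of order exactly $s$ at $v=0$, and $b$ is analytic near
$(0,0)$ with $b_0:=b(0,0)\neq0$.

Put $\Omega=\Delta\times\{|w|<\epsilon'\}$. Taking $\epsilon'$ and then $\epsilon$ small
enough, we arrange the following.
\begin{itemize}
\item The map $(v,w)\mapsto(u,y)=(\gamma(v)(1+w),v^n)$ is an open immersion of
$\Omega$ into the region where $F=[m]_*(E(\Phi)\otimes K)$. Indeed, it is \'etale, and
the ratios of the $n$ critical points over a given $y$ tend to the $n$th roots of
unity, so the $n$ disks around them are disjoint.
\item On $\Omega$ we have $K(u)\cong K(v)^{-1}$.
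\item The substitution $w_1=w\,(b/b_0)^{1/2}$ is an automorphism of $\Omega$ over
$\Delta$.
\end{itemize}
On $\Omega$, we then have
\[
 E(\Phi)\otimes K(u)\cong E(\Phi_0)\otimes K(v)^{-1}\otimes E(b_0v^{-s}w_1^2).
\]
Let $Q$ be the first direct image with compact supports of $E(b_0v^{-s}w_1^2)$ on
$\Delta$. After the base change $v=v_1^2$, the coordinate
$\xi=b_0^{1/2}v_1^{-s}w_1$ identifies the fibers of $\Omega$ with open disks in
$\aff^{1,\an}$, and the sheaf with $E(\xi^2)$. For small $\epsilon$, these disks are so
large that $E(\xi^2)$ is acyclic at all radii beyond some smaller disk (Lemma
\ref{Lacyclic}). So on each fiber both $R\Gamma_c$ and $R\Gamma$ are equal to
$R\Gamma_c(\aff^{1,\an},E(\xi^2))$. By Lemma \ref{Lindex}, this is one-dimensional and
sits in degree $1$. Hence $Q$ becomes constant of rank one on the double cover, and
so it is a Kummer sheaf.

Extension by zero from $\Omega$ now gives a morphism
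\begin{equation}\label{Estationary}
 [n]_*\bigl(E(\Phi_0)\otimes K^{-1}\otimes Q\bigr)\longrightarrow G'
 \qquad\text{on }\{0<|y|<\epsilon^n\}.
\end{equation}
On the stalk at $y$, follow it by the map $H^1_c(A,F_y)\to H^1(A,F_y)$ and by
restriction to $\Omega_y$. The composite is the map that forgets supports on
$\Omega_y$, which we have just seen is an isomorphism. So \eqref{Estationary} is
injective. Both sides have rank $n$, so it is an isomorphism. Finally, by (E1) we may
replace $\Phi_0$ by its polar part near $v=0$. Thus $G'$ is elementary of type
$(n,s)$.
\end{proof}

\subsection{Existence of models.}

\begin{thm}\label{Tmodel}
Every irreducible representation of $I$ over $\Lambda$ has a model.
\end{thm}

\begin{proof}
By Lemmas \ref{Lclifford}(ii) and \ref{Leasy}(ii), it suffices to treat a
$P$-irreducible $V$. Let $p^a$ be its dimension and $s$ its Swan conductor. We use
induction on $a$, and for fixed $a$ on $s$. The case $a=0$ is Lemma \ref{Leasy}(i). So
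assume $a>0$, which forces $s>0$.

Suppose that $p^a$ divides $s$. By Lemma \ref{Ltwist}, $V=V_0\otimes\chi$ with
$\sw(V_0)<s$ and $\sw(\chi)=s/p^a$. Then $V_0$ has a model by induction, and $V$ has
one by Lemma \ref{Leasy}(iii).

Suppose that $p^a$ does not divide $s$, and take $W$ as in Proposition
\ref{Plaumon}. Its dimension $p^a+s$ is not divisible by $p^a$. By Lemma
\ref{Lclifford}(ii), $W$ is induced from a $P$-irreducible representation of some
$I_e$, whose dimension must be $p^{a'}$ with $a'<a$. As $I_e$ is again the Galois group
of a Laurent series field over $k$, that representation has a model by induction. So
$W$ has a model by Lemma \ref{Leasy}(ii), and $V$ has one by Proposition
\ref{Pfourier}.
\end{proof}

\section{The main result}\label{Smain}

We now allow coefficients in $\Fl$ or $\Zl$. The case of $\Ql$ follows by choosing a
lattice. We begin with the local statement.

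\begin{prop}\label{Plocal}
Let $V$ be a representation of $I$ over $\Fl$ or $\Zl$, and let $0<\rho<1$. There are
a finite set $B\subset\{0<|t|<\rho\}$ and a local system $L$ on $D^*\setminus B$ with
boundary germ $V^\natural$, of Kummer type at $0$ and at $B$, such that the monodromy
at each $b\in B$ has $p$-power order and $\sum_{b\in B}\drop_b(L)=\sw(V)$.
\end{prop}

\begin{proof}
The statement is stable under direct sums. It is stable under tensoring with a tame
$T$, which multiplies both $\sum\drop_b$ and $\sw$ by the rank of $T$. It is also stable
under induction from $I_e$, which changes neither. By Lemma \ref{Lclifford}(i), we may
therefore assume that $V$ is $P$-irreducible. Over $\Fl$, the result is then Theorem
\ref{Tmodel} combined with Lemma \ref{Lunfold}.

Now let $V$ be defined over $O$, and let $(B,\bar L)$ be a solution for its reduction
$\bar V$. Glue $\bar L$ to the canonical lift of a Katz--Gabber extension of $\bar V$,
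and extend it over the punctured residue disk of $\infty$, where it is tame. By
\S\ref{Scanonical}, the result is algebraic. Enlarging $O$, we view it as a
representation $\bar\sigma$ of $\pi_1(\GG_{m,C}\setminus B)$ over $O/\lambda$. This
profinite group is free on suitable generators $\gamma_b$ of inertia groups at the
points $b\in B\cup\{\infty\}$. For $b\in B$, lift $\bar\sigma(\gamma_b)$ to a matrix over
$O$ of the same order; as this order is prime to $\ell$, the lift exists and has the
same drop. Lift $\bar\sigma(\gamma_\infty)$ arbitrarily. We obtain an $O$-local system
$L'$ on $D^*\setminus B$ with reduction $\bar L$.

It remains to compute the boundary germ of $L'$. Let $k((u))/k((t))$ trivialize
$\bar V$. On a boundary annulus in the $u$-disk, the monodromy group of
$L'/\lambda^\nu$ is an $\ell$-group. A Galois cover of an annulus of degree prime to $p$
is a Kummer cover (\cite[\S6.3]{Be93}). So $L'/\lambda^\nu$ is trivialized by the
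canonical lift of some $k((u^{1/\ell^\mu}))$. Hence the boundary germ of $L'$ is
$(V')^\natural$ for an $O$-representation $V'$ of $I$ that lifts $\bar V$. The
restrictions of $V$ and $V'$ to $P$ are isomorphic, so $V'\cong V\otimes T$ for the tame
character $T=\Hom_P(V,V')$. Take $L=L'\otimes(T^\natural)^{-1}$.
\end{proof}

For the rest of the paper, $\mc X$ is a smooth projective curve over $\OO_C$ with
connected special fiber $X$, and $\mc Z\subset\mc X$ is a nonempty finite union of
disjoint sections, with special fiber $Z$. We write $j\colon U=X\setminus Z\to X$ for the
inclusion, and $\mc V$ is a local system on $U$. Given a lift $(B,\mc L)$ of $\mc V$ in
the sense of \S\ref{Sintro}, let $\mc F$ be the sheaf on $\mc X_C$ obtained from
$\mc L_C$ by direct image across $B$ and extension by zero across $\mc Z_C$. The next
lemma is a simple case of the vanishing cycle formulas of Deligne and Kato
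(\cite{La81}, \cite{Ka}).

\begin{lem}\label{Lnearby}
Assume that the coefficients are in $\Fl$. Then $R^0\Psi\mc F=j_!\mc V$, and
$R^i\Psi\mc F=0$ for $i\geq2$. The sheaf $R^1\Psi\mc F$ is supported on $Z$, and its total
dimension is the difference of the two sides of \eqref{Eineq}.
\end{lem}

\begin{proof}
On $U$ we have $R\Psi\mc F=\mc V$, by local acyclicity of smooth morphisms. Let $z\in Z$.
The Milnor fiber at $z$ is a limit of affine curves over $C$, so its cohomology vanishes
in degrees at least $2$. It is irreducible and meets $\mc Z_C$, where the stalk of $\mc F$
is zero. So a section of $\mc F$ over it vanishes generically, and hence everywhere.
Finally, let $n$ be the rank. By proper base change and the
Grothendieck--Ogg--Shafarevich formula in both characteristics,
\[
 n\chi(U)-\sum_b\drop_b(\mc L)=\chi(\mc X_C,\mc F)
 =n\chi(U)-\sum_z\sw_z(\mc V)-\sum_z\dim(R^1\Psi\mc F)_z .\qedhere
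\]
\end{proof}

\begin{thm}\label{Tmain}
Let $\mc V$ be any local system on $U$ with coefficients in $\Fl$ or $\Zl$. There are a
finite set $B\subset(\mc X\setminus\mc Z)_C(C)$, specializing into $Z$, and a local system
$\mc L$ on $\mc X\setminus(\mc Z\cup\overline B)$ with the following properties.
\begin{enumerate}
\item $\mc L|_U\cong\mc V$.
\item The local monodromy at each $b\in B$ is finite of $p$-power order. For each
$z\in Z$, the sum of $\drop_b(\mc L)$ over the points $b$ specializing to $z$ is
$\sw_z(\mc V)$.
\item $R\Psi\mc F\cong j_!\mc V$. In particular,
$H^i_c(\mc X_C\setminus\mc Z_C,\mc F)\cong H^i_c(U,\mc V)$ for all $i$.
\end{enumerate}
The set $B$ can be taken inside any given analytic neighborhood of $\mc Z_C$.
\end{thm}

\begin{proof}
For $z\in Z$, identify the residue disk of $z$ with $\{|t|<1\}$, using a local equation
$t$ of $\mc Z$. Apply Proposition \ref{Plocal} to $V_z$, with $\rho$ as small as desired,
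and let $B$ be the union of the resulting sets. Glue the resulting local systems to
$\mc V^\natural$ along boundary annuli. For $\Zl$-coefficients, this step and the next are
carried out compatibly modulo each $\lambda^\nu$. By \S\ref{Scanonical}, we obtain an
algebraic local system $\mc L_C$ on $\mc X_C\setminus(\mc Z_C\cup B)$, and it satisfies (ii).

The scheme $\mc X\setminus(\mc Z\cup\overline B)$ is affine, with special fiber $U$. Let $R$
be its coordinate ring and $\hat R$ the $p$-adic completion of $R$. The torsor of bases of
$\mc L_C$, taken over a finite coefficient ring, is a finite \'etale $R[1/p]$-algebra.
Over $\hat R[1/p]$, that is, on the tube of $U$, it is the generic fiber of the finite
\'etale $\hat R$-algebra that lifts the torsor of bases of $\mc V$. By the
Beauville--Laszlo lemma \cite{BL}, the two glue to a finite locally free $R$-algebra. This
algebra is \'etale, since it is so on both fibers. We obtain $\mc L$, together with (i).

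Over $\Fl$, part (iii) follows from (ii), Lemma \ref{Lnearby} and proper base change. Over
$\Zl$, the formation of $\mc F$ commutes with reduction, because the monodromy at $B$ has
order prime to $\ell$. Drops and Swan conductors are unchanged by reduction. So (iii) holds
modulo $\lambda$, and then modulo each $\lambda^\nu$ by d\'evissage.
\end{proof}

If we do not insist that the lift be algebraic, the set $B$ can be dispensed with.

\begin{cor}\label{Canalytic}
If $\mc V$ has coefficients in $\Fl$, then $\mc V^\natural$ extends from the tube of $U$ to
a local system $L$ on all of $(\mc X_C\setminus\mc Z_C)^\an$ such that
\[
 R\Gamma_c\bigl((\mc X_C\setminus\mc Z_C)^\an,L\bigr)\cong R\Gamma_c(U,\mc V).
\]
\end{cor}

\begin{proof}
Repeat the construction of $\mc L_C$, using the models of Theorem \ref{Tmodel} in place of
their unfoldings. The resulting sheaf $L$ agrees with $\mc F^\an$ outside small punctured
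disks around $\mc Z_C$. On these disks, each of the two sheaves is the direct sum of a
common tame part and a wild part. The wild parts are successive extensions of direct images
of sheaves as in Lemma \ref{Lacyclic}. So they are acyclic at all radii, provided that the
disks are small and the exponents $N$ are large. Dividing by the extensions by zero of the
wild parts thus does not change $R\Gamma_c$, and it makes the two sheaves isomorphic. Now
apply Theorem \ref{Tmain}(iii).
\end{proof}

\begin{rem}\label{Rquaternion}
The monodromy group of $\mc L$ must be allowed to be larger than that of $\mc V$. Let $p=2$.
The quaternion group $Q_8$ acts on the elliptic curve $y^2+y=x^3$, freely away from the
origin, and with lower ramification breaks $1$ and $3$ at the origin. Its two-dimensional
irreducible representation gives a local system on $\aff^1_k$ with Swan conductor $3$ at
infinity. Every nontrivial element of $Q_8$ has drop $2$ in this representation, so no lift
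with monodromy group $Q_8$ gives equality in \eqref{Eineq}. Our construction enlarges the
group even in rank one, so it does not reprove the Oort conjecture.
\end{rem}

\end{document}
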